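\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vare}{\varepsilon}
\newcommand{\neps}{\nu,\varepsilon}
\newcommand{\Rey}{\mathrm{Re}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Small obstacles at large local Reynolds number]
{The vanishing viscosity limit around a small rough obstacle at large local Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider three-dimensional flow with viscosity $\nu$ outside an obstacle of size $\vare$, with the no-slip condition. Convergence to the full-space Euler flow is known when $\vare\leq c\nu$, that is, when the flow at the scale of the obstacle is very viscous. We prove that every smooth body can be approximated arbitrarily well by a fixed body, with the same topology and a continuous surface of finite area, for which convergence holds as soon as $\vare|\log\nu|^{50}\to0$. The result applies to all Leray solutions whose data converge in $L^2$, and it allows every power law between $\vare$ and $\nu$. For the same body, the mean drag coefficient of every Leray solution is bounded by a power of the logarithm of the Reynolds number, whereas Hopf's classical bound is exponential. If the shape may depend on the Reynolds number, then it can be taken smooth, the drag coefficient is bounded, and no relation between $\vare$ and $\nu$ is needed.
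\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the effect of a small solid body on a slightly viscous flow, in the regime where the wake of the body is expected to be turbulent. Let $K\subset\R^3$ be a compact obstacle and set $\Pi_\vare=\R^3\setminus\vare K$. Let $u$ be a smooth solution of the Euler equations in $\R^3\times[0,T]$. Let $u^{\neps}$ be a Leray solution of the Navier-Stokes equations in $\Pi_\vare$, with viscosity $\nu$ and the no-slip condition, whose initial velocity converges to that of $u$ in $L^2$. Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILN} proved that $u^{\neps}\to u$ in $L^\infty(0,T;L^2)$ if $\vare\leq c\nu$, with $c$ small. They singled out the weakening, and eventual removal, of this condition as the problem of greatest physical interest left open by their work.

We show that, for a dense set of shapes $K$, the condition can be replaced by
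\begin{equation}\label{logcond}
\vare\,|\log\nu|^{50}\to0.
\end{equation}
The obstacle is obtained from an arbitrary smooth body by moving its surface outward by a continuous function, which is as small as we wish both uniformly and in $W^{1,1}$. It does not depend on $\vare$, on $\nu$ or on the flow. Condition \eqref{logcond} allows the local Reynolds number, which is of order $\vare/\nu$, to exceed every power of $1/\vare$.

The same construction answers a question which does not involve small obstacles. Newton's drag law predicts that the drag coefficient $C_D$ of a body in a uniform stream stays bounded as the Reynolds number $\Rey$ grows. We prove that, for our obstacle and for every Leray solution, the time-averaged drag coefficient satisfies
\begin{equation}\label{dragintro}
C_D\leq C\log^{100}(2+\Rey).
\end{equation}
We also prove two companion results. For smooth bodies whose fine structure depends on the Reynolds number, the logarithms in \eqref{logcond} and \eqref{dragintro} disappear. For fixed bodies of class $C^{0,\alpha}$, with any $\alpha<1$, we obtain a polynomial drag bound and convergence for $\vare\leq\nu^\gamma$ with some $\gamma<1$. In all three cases the obstacles are specially constructed. We do not settle the problem for a fixed smooth body such as a ball, nor in dimension two.

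With the no-slip condition, the vanishing viscosity limit in a fixed smooth domain is open in general. Kato \cite{Kato} characterized convergence in terms of the dissipation near the wall; see \cite{MM} for a survey. Vasseur and Yang \cite{VY} bounded the distance to the Euler flow \emph{in the same domain}, uniformly in $\nu$. Their estimate involves the exponential of the Lipschitz norm of that flow, and this norm is of order $1/\vare$ outside a small obstacle. The theorem of \cite{ILN} has been extended to porous media \cite{LM,Hofer} and to fluids of variable density \cite{HS}, in each case at small local Reynolds number. The article \cite{HS} also improves the rate of convergence in dimension three from $\sqrt\nu$ to $\nu$, and asks again what happens without the smallness condition.

Upper bounds for drag go back to Hopf \cite{Hopf41}, whose extension of the boundary data leads to $C_D\leq e^{C\Rey}$ for a smooth body. The background method of Doering and Constantin \cite{DC}, reviewed in \cite{FAW}, gives bounds independent of the viscosity when the driving velocity is tangent to the wall. Kumar and Garaud \cite{KG} treated in this way a flat plate parallel to the stream. For bluff bodies the difficulty is the pressure drag. The skin friction is bounded in \cite{VY}, and Tilgner \cite{Tilgner} bounded the dissipation past a sphere in terms of the unknown amplitude of the velocity. To our knowledge, \eqref{dragintro} is the first unconditional bound of less than exponential growth for time-dependent flow past a fixed three-dimensional bluff body.

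The mechanism is the following. The energy method requires a divergence-free field which leads the stream around the body, and whose strain is controlled by the dissipation. Near a smooth wall this control comes from Hardy's inequality, which is critical, and this is the source of Hopf's exponential. Suppose instead that the body is covered with thin hairs. Between the hairs a much better Poincar\'e inequality holds, while each hair sits in a flow of small Reynolds number. We can therefore deflect the stream \emph{inside} the coat of hairs. The friction exerted by many small holes, and the logarithmic cut-offs which describe it, are classical in homogenization \cite{RT,CM,Allaire}, and we borrow them from there.

The main difficulty is to make a single obstacle work for all viscosities. Hairs designed for one viscosity become bluff bodies at a smaller one and need hairs of their own, and these must not block the coat used at the larger viscosity. We arrange this with nested families of hairs of slowly decreasing height. The comparison field is then built by collapsing the hairs onto their axes, one scale at a time.

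There are four further sections. In Section 2 we state the convergence theorems and reduce them to an extension problem. In Section 3 we study a single coat of hairs, which suffices for the smooth and H\"older obstacles. In Section 4 we construct the obstacle for which \eqref{logcond} suffices. In Section 5 we prove the drag bounds and list some open problems.

\section{Main theorem}

Let $\Omega\subset\R^3$ be a smooth bounded domain with connected exterior, with boundary $\Sigma$ and outward normal $n$. Fix $h_0\in(0,1)$ such that
\[X(y,z)=y+zn(y),\qquad y\in\Sigma,\quad|z|\leq h_0,\]
gives coordinates on a collar of $\Sigma$. We regard $y$ and $z$, and hence all functions on $\Sigma$, as functions on the collar. Fix a ball $B_\rho$, centered at the origin, containing $\Omega$ and the collar. For a continuous function $f:\Sigma\to[0,h_0/2]$, set
\[K_f=\overline\Omega\cup\{X(y,z):0\leq z\leq f(y)\}.\]
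This set is the image of $\overline\Omega$ under a homeomorphism of $\R^3$.

For $K=K_f$ we consider the problem
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\partial_tu^{\neps}+u^{\neps}\cdot\nabla u^{\neps}+\nabla\pi^{\neps}=\nu\Delta u^{\neps}&\text{in }\Pi_\vare\times(0,T),\\
\dive u^{\neps}=0&\text{in }\Pi_\vare\times(0,T),\\
u^{\neps}=0&\text{on }\partial\Pi_\vare\times(0,T),\\
u^{\neps}(\cdot,0)=\vartheta&\text{in }\Pi_\vare.
\end{array}\right.
\end{equation}
Here $\vartheta$ belongs to $L^2_\sigma(\Pi_\vare)$, the closure in $L^2$ of the divergence-free test fields. A \emph{Leray solution} is a weak solution in $C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1_0)$ which satisfies the energy inequality starting from time zero. Such solutions exist without any regularity of the boundary \cite{Hopf51}. We extend them by zero to the obstacle. Integrals are taken over $\R^3$ unless otherwise indicated, and $\|\cdot\|$ is the norm of $L^2(\R^3)$.

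Let $u\in C^1([0,T];H^3(\R^3))$ be a solution of the Euler equations, with pressure $\pi$ and initial velocity $u_0$. Set $U=\max_t|u(0,t)|$ and
\[\mathcal E=\sup_{0\leq t\leq T}\|u^{\neps}-u\|+\Bigl(\nu\int_0^T\|\nabla(u^{\neps}-u)\|^2\,dt\Bigr)^{1/2}.\]

\begin{theorem}\label{main}
For every $\Omega$ and every $\eta>0$ there is a continuous function $f$ on $\Sigma$, with $0\leq f\leq\eta$ and $\|\nabla f\|_{L^1(\Sigma)}\leq\eta$, such that $K=K_f$ has the following property. For every Euler solution $u$ as above there is $C=C(K,u,T)$ such that
\[\mathcal E\leq C\Bigl(\|\vartheta-u_0\|+\nu+\vare\log^{50}\bigl(2+\tfrac\vare\nu\bigr)\Bigr)\]
for all $\vare,\nu\in(0,1]$ and all Leray solutions of \eqref{NS}. In particular, $\mathcal E\to0$ if $\nu\to0$, $\|\vartheta-u_0\|\to0$ and \eqref{logcond} holds.
\end{theorem}

\begin{theorem}\label{second}
Let $\Omega$ and $\eta>0$ be given. The following estimates hold for all $\vare,\nu\in(0,1]$ and all Leray solutions, with $C$ independent of $\vare$, $\nu$ and $\vartheta$.
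\begin{enumerate}
\item There are smooth functions $f_R$, $R\geq1$, with $0\leq f_R\leq\eta$, such that for $K=K_{f_R}$ and $R=1+4U\vare/\nu$,
\[\mathcal E\leq C\bigl(\|\vartheta-u_0\|+\nu+\vare\bigr).\]
\item For every $\alpha\in(0,1)$ there are $\kappa=\kappa(\alpha)$ and $f\geq0$, with $\|f\|_{C^{0,\alpha}}\leq\eta$, such that for $K=K_f$,
\[\mathcal E\leq C\bigl(\|\vartheta-u_0\|+\nu+\vare(1+\vare/\nu)^\kappa\bigr).\]
\end{enumerate}
\end{theorem}

We have made no attempt to optimize the exponents. Both theorems come from a quantitative version of Hopf's extension problem.

Let $R\geq1$. An \emph{$R$-extension} for $K$ is a linear map which assigns to each $e\in\R^3$ a divergence-free field $b_e\in C_c^\infty(B_\rho)$, equal to $e$ near $K$, such that, for $|e|\leq1$,
\begin{equation}\label{E1}
\int|\nabla b_e|\,|w|^2\leq\frac1R\int|\nabla w|^2\qquad\text{for all }w\in H^1_0(\R^3\setminus K).
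\end{equation}
Its \emph{cost} is the supremum over $|e|\leq1$ of
\begin{equation}\label{E2}
\frac1R\int|\nabla b_e|^2+\int|e-b_e|^2|\nabla b_e|+\int|b_e|^2.
\end{equation}
Let $D_K(R)$ be one plus the infimum of the costs of all $R$-extensions. Clearly
\begin{equation}\label{mono}
D_K(R)\leq(R'/R)\,D_K(R')\qquad\text{if }R\leq R'.
\end{equation}

\begin{proposition}\label{ext}
Given $\Omega$, $\eta>0$ and $\alpha\in(0,1)$, there exist:
\begin{enumerate}
\item a continuous $f$, with $0\leq f\leq\eta$ and $\|\nabla f\|_{L^1}\leq\eta$, such that $D_{K_f}(R)\leq C\log^{100}(2+R)$;
\item smooth functions $f_R$, with $0\leq f_R\leq\eta$, such that $D_{K_{f_R}}(R)\leq C$;
\item a function $f\geq0$, with $\|f\|_{C^{0,\alpha}}\leq\eta$, such that $D_{K_f}(R)\leq CR^{2\kappa}$, where $\kappa=\kappa(\alpha)$.
\end{enumerate}
Each bound holds for all $R\geq1$, with $C$ independent of $R$.
\end{proposition}

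This proposition is proved in Sections 3 and 4. The second ingredient is an energy estimate, which follows the scheme of \cite{Kato,ILN}.

\begin{lemma}\label{energy}
Let $\vare,\nu\in(0,1]$ and $R=1+4U\vare/\nu$. Then, with $C=C(\rho,u,T)$,
\[\mathcal E^2\leq C\bigl(\|\vartheta-u_0\|^2+\nu^2+\vare(\vare+\nu)D_K(R)\bigr).\]
\end{lemma}

\begin{proof}
We first make the Euler flow uniform near the obstacle. Set $V(t)=u(0,t)$ and
\[\psi(x,t)=\int_0^1\bigl(u(sx,t)-V(t)\bigr)\times sx\,ds.\]
Then $\curl\psi=u-V$, $|\psi|\leq C|x|^2$ and $|\nabla\psi|+|\partial_t\psi|\leq C|x|$. Let $\zeta$ be a standard cut-off, equal to $1$ on $B_{\rho\vare}$ and supported in $B_{2\rho\vare}$, and let $\tilde u=u-\curl(\zeta\psi)$. We have $\tilde u=V$ on $B_{\rho\vare}$. The field $\tilde u-u$ is supported in $B_{2\rho\vare}$ and is bounded, together with its first derivatives in $x$ and $t$, uniformly in $\vare$. Therefore $G=\partial_t\tilde u+\tilde u\cdot\nabla\tilde u+\nabla\pi$ satisfies $\|G\|^2\leq C\vare^3$.

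Take an $R$-extension of cost at most $D=D_K(R)$, and set
\[B(x,t)=b_{V(t)}(x/\vare),\qquad v=\tilde u-B,\qquad W=u^{\neps}-v.\]
The field $v$ is divergence-free and vanishes near $\vare K$. Since $\tilde u=V$ near the support of $B$,
\[\partial_tv+v\cdot\nabla v=-\nabla\pi+G-\partial_tB-(V-B)\cdot\nabla B.\]
Rescaling \eqref{E1} gives
\begin{equation}\label{absorb}
\int|\nabla B||W|^2\leq\frac{U\vare}R\|\nabla W\|^2\leq\frac\nu4\|\nabla W\|^2.
\end{equation}
Rescaling \eqref{E2}, and using $\nu\vare R=\nu\vare+4U\vare^2$, gives
\begin{multline}\label{costs}
\nu\|\nabla(v-u)\|^2+\int|V-B|^2|\nabla B|\\
+\|v-u\|^2+\|G-\partial_tB\|^2\leq C\vare(\vare+\nu)D.
\end{multline}

After truncation at infinity and mollification, $v$ is an admissible test field in \eqref{NS}. Combining the resulting identity with the energy inequality, as in the proof of weak-strong uniqueness, we obtain
\begin{multline*}
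\frac12\|W(t)\|^2+\nu\int_0^t\|\nabla W\|^2\leq\frac12\|W(0)\|^2\\
-\int_0^t\!\!\int\bigl[\nu\nabla v:\nabla W+(W\cdot\nabla v)\cdot W+(\partial_tv+v\cdot\nabla v)\cdot W\bigr].
\end{multline*}
The pressure does not contribute. By \eqref{absorb}, the three space integrals on the right are bounded in absolute value by, respectively,
\begin{gather*}
\nu\|\Delta u\|\|W\|+\nu\|\nabla(v-u)\|^2+\tfrac\nu4\|\nabla W\|^2,\\
C\|W\|^2+\tfrac\nu4\|\nabla W\|^2,\\
\|G-\partial_tB\|\|W\|+\int|V-B|^2|\nabla B|+\tfrac\nu4\|\nabla W\|^2.
\end{gather*}
The lemma follows from \eqref{costs} and Gronwall's inequality.
\end{proof}

\noindent{\bf Proof of Theorems \ref{main} and \ref{second}:}
We insert the bounds of Proposition \ref{ext} in Lemma \ref{energy}. If $\vare\leq\nu$ then $D_K(R)\leq C$, so that $\vare(\vare+\nu)D_K(R)\leq C\nu^2$. Otherwise this term is at most $2\vare^2D_K(R)$. \qed

\medskip

\noindent{\bf Remark 1:} The natural initial velocity is the orthogonal projection $\vartheta$ of $u_0$ on $L^2_\sigma(\Pi_\vare)$, which has the same vorticity as $u_0$ in the fluid. It satisfies $\|\vartheta-u_0\|\leq C\vare^{3/2}$ for every $K\subset B_\rho$. Indeed, if $\Psi(x)=\int_0^1u_0(sx)\times sx\,ds$, then $u_0-\curl(\zeta\Psi)$ belongs to $L^2_\sigma(\Pi_\vare)$ and lies within that distance of $u_0$. For smooth obstacles this rate is proved in \cite{IK}.

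\medskip

\noindent{\bf Remark 2:} For a fixed smooth obstacle, Hopf's cut-off and Hardy's inequality give $D_K(R)\leq e^{CR}$. Lemma \ref{energy} then yields convergence only for $\vare\leq c\nu|\log\nu|$.

\section{A single coat of hairs}

In this section and the next, $C$ denotes constants which depend only on $\Omega$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and we set $\phi(t)=\chi(2t-1)$. Thus $\phi=1$ on $[0,1/2]$ and $\phi=0$ on $[1,\infty)$.

We construct $a=e-b_e$ rather than $b_e$, with $|e|\leq1$. All our formulas are linear in $e$. They are written in the collar, and the fields are extended by $0$ to $\Omega$ and by $e$ beyond the collar.

We need two lemmas. The first is the Poincar\'e inequality between the hairs.

\begin{lemma}\label{poincare}
Let $0<2s\leq\ell$, with $\ell$ small in terms of $\Omega$. Let $E$ be a measurable subset of the collar. Assume that for each $X(y,z)\in E$ there is $p\in\Sigma$, with $|y-p|\leq\ell$, such that $X(y',z)\in K$ whenever $|y'-p|\leq s$. Then
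\[\int_E|w|^2\leq C\ell^2\log(\ell/s)\int|\nabla w|^2\qquad\text{for all }w\in H^1_0(\R^3\setminus K).\]
\end{lemma}

\begin{proof}
We may assume that $w$ is smooth. If a function $v$ in the plane vanishes on the disk of radius $s$, then along each ray
\[|v(r)|^2\leq\log(r/s)\int_s^r|\partial_rv|^2\,r'\,dr'.\]
Hence, on the disk of radius $C\ell$, the integral of $|v|^2$ is at most $C\ell^2\log(\ell/s)$ times that of $|\nabla v|^2$.

Fix $z$, and choose a maximal $\ell$-separated family among the points $p$ associated with this value of $z$. The disks of radius $2\ell$ around them cover the slice of $E$, and the disks of radius $C\ell$ have bounded overlap. We apply the planar inequality in a chart around each point, sum, and integrate in $z$.
\end{proof}

The second lemma makes a field avoid a hair without creating divergence. For $p\in\Sigma$, let $\xi_p(x)$ be the component of $x-p$ orthogonal to $n(p)$. It is an affine function of $x$, and $|\xi_p|\leq C|y-p|$ in the collar.

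\begin{lemma}\label{collapse}
Let $a$ be smooth and divergence-free, let $\theta$ be a smooth function, and set
\[\Theta(x)=x-\theta(x)\xi_p(x),\qquad\Theta^*a=\adj(\nabla\Theta)\,(a\circ\Theta),\]
where $\adj(\nabla\Theta)$ is the adjugate of the Jacobian matrix. Then $\Theta^*a$ is divergence-free, equals $a$ outside the support of $\theta$, and vanishes in the interior of $\{\theta=1\}$. Moreover,
\begin{gather*}
|\Theta^*a|\leq C|\nabla\Theta|^2|a\circ\Theta|,\\
|\nabla(\Theta^*a)|\leq C|\nabla\Theta|^3|(\nabla a)\circ\Theta|+C|\nabla\Theta||\nabla^2\Theta||a\circ\Theta|.
\end{gather*}
\end{lemma}

\begin{proof}
Piola's identity, which does not require $\Theta$ to be invertible, gives $\dive\Theta^*a=\det(\nabla\Theta)\,(\dive a)\circ\Theta=0$. In the interior of $\{\theta=1\}$ the map $\Theta$ is the projection on a line. There $\nabla\Theta$ has rank one, so its adjugate vanishes. The bounds hold because the adjugate is quadratic in the entries.
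\end{proof}

We now put one coat of hairs on a smooth graph. The cost in the next lemma does not depend on $R$.

\begin{lemma}\label{coat}
There are $h_*>0$ and $R_0$, depending only on $\Omega$, with the following property. Let $0<h\leq h_*$, $S\geq1$ and $R\geq\max\{R_0,S^2\}$. Let $F\in C^\infty(\Sigma)$ satisfy
\[0\leq F\leq h_*,\qquad|\nabla F|\leq S,\qquad|\nabla^2F|\leq S^2/h.\]
Then there is $g\in C^\infty(\Sigma)$, with
\[0\leq g\leq h,\qquad|\nabla g|\leq\tfrac12R^{25},\qquad|\nabla^2g|\leq\tfrac12R^{50}/h,\]
such that $D_{K_f}(R)\leq C(S/h)^4$ for every continuous $f$ with $F+g\leq f\leq F+g+h/8$.
\end{lemma}

\begin{proof}
We take $h_*$ so small that all the sets below lie in the collar. Set $H=z-F(y)$ and
\[\lambda=h/S,\qquad\ell=c\lambda(R\log R)^{-1/2},\qquad r=\lambda R^{-12},\qquad s=\lambda R^{-24}.\]
The small constant $c=c(\Omega)$ is chosen below, and $R_0$ is chosen after it. Let $P$ be a maximal $\ell$-separated subset of $\Sigma$, so that $\#P\leq C\ell^{-2}$, and define
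\[g(y)=h\sum_{p\in P}\phi(|y-p|/s).\]
The terms have disjoint supports. Since $h/s=SR^{24}$ and $S^2\leq R$, the bounds on $g$ hold.

\emph{The field.} Let
\[a_0=\curl\bigl[(1-\chi(4H/h-1))\,\tfrac12e\times x\bigr].\]
It vanishes for $H\leq h/4$ and equals $e$ for $H\geq h/2$. It satisfies $|a_0|\leq C/\lambda$ and $|\nabla a_0|\leq C/\lambda^2$. For each $p\in P$ we apply Lemma \ref{collapse} with
\[\theta=\chi\Bigl(\frac{\log(|y-p|/2s)}{\log(r/2s)}\Bigr)\,\chi(H/h-2).\]
These functions have disjoint supports. Call the resulting field $a$.

The map $\Theta$ changes $H$ by at most $CSr\leq h/16$, so $a=0$ where $H<3h/16$. Also $a=0$ where $|y-p|<2s$ and $H<2h$. Hence $a$ vanishes near $K_f$.

Let $Z_p=\{|y-p|\leq r,\ 0\leq H\leq3h\}$ and $d_p=|y-p|+s$. In $Z_p$ we have $d_p\log R\leq\lambda$, and therefore
\[|\nabla\theta|+d_p|\nabla^2\theta|\leq\frac C{d_p\log R},\qquad|\nabla\Theta|\leq C,\qquad|\nabla^2\Theta|\leq\frac C{d_p\log R}.\]
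It follows that
\begin{equation}\label{grad1}
|a|\leq\frac C\lambda,\qquad|\nabla a|\leq\frac C{\lambda^2}\mathbf 1_{\{0\leq H\leq h/2\}}+Cq,\qquad q=\sum_{p\in P}\frac{\mathbf 1_{Z_p}}{\lambda d_p\log R}.
\end{equation}

\emph{Proof of \eqref{E1}.} Suppose that $0\leq H\leq h/2$ at $X(y,z)$, and take $p\in P$ with $|y-p|\leq\ell$. For $|y'-p|\leq s/2$ we have
\[f(y')\geq F(y')+h\geq F(y)+h-CS\ell\geq z.\]
By Lemma \ref{poincare}, the first term in the bound \eqref{grad1} for $|\nabla a|$ contributes at most $Cc^2R^{-1}\|\nabla w\|^2$ to \eqref{E1}. We fix $c$ so that $Cc^2\leq1/2$.

For the second term, cover the tubes $Z_p$ by cubes $Q$ from a grid of side $\lambda$. These cubes lie in $\{|H|\leq Ch\}$. Each meets at most $C(\lambda/\ell)^2\leq CR^2$ tubes, and
\[\int_{Q\cap Z_p}q^{3/2}\leq C(r/\lambda)^{1/2}=CR^{-6}.\]
Thus $\|q\|_{L^{3/2}(Q)}\leq CR^{-8/3}$. Sobolev's inequality on each cube gives
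\[\int q|w|^2\leq CR^{-8/3}\Bigl(\|\nabla w\|^2+\lambda^{-2}\int_{|H|\leq Ch}|w|^2\Bigr).\]
Since $w=0$ for $H\leq0$, integration along the normals bounds the last integral by $Ch^2\|\nabla w\|^2$. As $h^2/\lambda^2=S^2\leq R$, we get $\int q|w|^2\leq CR^{-5/3}\|\nabla w\|^2$. This proves \eqref{E1} if $R_0$ is large.

\emph{The cost.} We have $\#P\leq C\lambda^{-2}R\log R$. By \eqref{grad1},
\begin{gather*}
\int|\nabla a|^2\leq\frac C{\lambda^4}+\frac{C\,\#P}{\lambda^2\log R}\leq\frac{CR}{\lambda^4},\\
\int|\nabla a|\leq\frac C{\lambda^2}+\frac{C\,\#P\,r}\lambda\leq\frac C{\lambda^2}.
\end{gather*}
Together with $|a|\leq C/\lambda$, this bounds \eqref{E2} by $C\lambda^{-4}$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{ext}, items (2) and (3):}
For item (2) and $R\geq R_0$, we apply Lemma \ref{coat} with $F=0$, $S=1$ and $h=\min\{\eta,h_*\}$, and we take $f_R=g$. For $R<R_0$ we take $f_R=f_{R_0}$ and use \eqref{mono}.

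For item (3), let $\beta=26/(1-\alpha)$, let $R_1$ be large, and set
\[R_{m+1}=R_m^{50},\qquad S_m=R_m^{1/2},\qquad h_m=R_m^{-\beta}.\]
Starting from $F_0=0$, let $g_m$ be given by Lemma \ref{coat} for $F_{m-1}$, $h_m$, $S_m$ and $R_m$, and let $F_m=F_{m-1}+g_m$. Then $|\nabla F_m|\leq R_m^{25}=S_{m+1}$ and $|\nabla^2F_m|\leq R_m^{50}/h_m\leq S_{m+1}^2/h_{m+1}$, so the induction continues. By interpolation,
\[\|g_m\|_{C^{0,\alpha}}\leq Ch_m^{1-\alpha}R_m^{25}=C/R_m.\]
Hence $f=\sum g_m$ has norm at most $\eta$ if $R_1$ is large. Moreover $F_m\leq f\leq F_m+h_m/8$, so that $D_{K_f}(R_m)\leq CR_m^{4\beta+2}$ for every $m$. Every $R\geq R_1$ satisfies $R\leq R_m\leq R^{50}$ for some $m$. By \eqref{mono}, item (3) holds with $\kappa=25(4\beta+3)$. \qed

\section{One obstacle for all Reynolds numbers}

In the preceding proof each coat treats all the earlier hairs as part of a smooth graph of very large slope, and this costs a power of $R$. We now prove item (1) of Proposition \ref{ext}, by dealing with each hair at its own scale. Throughout, $J$ is an integer which is large in terms of $\Omega$ and $\eta$.

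\subsection{The obstacle}

We divide the integers $j\geq J$ into blocks, writing $m(j)=m$ if $J^m\leq j<J^{m+1}$. The index $j$ will serve for $R=e^j$, and the hairs in block $m$ will have radius $r_m$. We set
\[r_0=1,\qquad r_m=\exp(-10J^{m+1})\quad(m\geq1),\qquad\delta_j=\frac1j-\frac1{j+1}.\]
Note that $r_m\leq r_{m-1}^J$ and $r_{m(j)}\leq e^{-10j}$.

We define by induction finite sets $\emptyset=P_{J-1}\subset P_J\subset P_{J+1}\subset\dots\subset\Sigma$. Once block $k\geq1$ is completed, we write
\[Q_k=P_{J^{k+1}-1},\qquad N_k=\#Q_k,\qquad\Sigma_k=\{y\in\Sigma:\dist(y,Q_k)\leq2r_k\}.\]
We also set $\Sigma_0=\Sigma$ and $N_0=1$. For $0\leq k<m(j)$, let
\[\ell_{j,k}=j^{-12}\min\bigl\{r_k,\,(r_ke^{-j})^{1/2}\bigr\}.\]
To obtain $P_j$ from $P_{j-1}$, we take $k=0,\dots,m(j)-1$ in turn. For each $k$ we add, one at a time and for as long as possible, points of $\Sigma_k$ at distance greater than $\ell_{j,k}$ from all the points already chosen. In the end,
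\begin{equation}\label{net}
\dist(y,P_j)\leq\ell_{j,k}\qquad\text{for }y\in\Sigma_k,\quad0\leq k<m(j).
\end{equation}

\begin{lemma}\label{count}
Let $m=m(j)$. Then $\ell_{j,k}\geq r_m^{1/10}$ for $k<m$, the set $P_j$ is $r_m^{1/10}$-separated, and
\[\#P_j\leq Cr_m^{-1/5},\qquad\sum_{k\geq0}N_kr_k\leq C,\qquad\#P_j\leq Cj^{52}e^j.\]
\end{lemma}

\begin{proof}
For $J$ large we have
\[\ell_{j,k}\geq j^{-12}e^{-j/2}r_{m-1}\geq\exp(-J^{m+1})=r_m^{1/10}.\]
This gives the separation and the first bound, which implies the second.

The set $\Sigma_k$ is covered by $N_k$ disks of radius $Cr_k$. Hence the number of points added for the pair $(j,k)$ is at most
\[CN_kr_k^2/\ell_{j,k}^2\leq Cj^{24}N_k(1+r_ke^j).\]
Summing over $k$ and over the indices up to $j$, we find
\begin{equation}\label{rec}
\#P_j\leq Cj^{26}\bigl(e^j+N_{m(j)-1}\bigr).
\end{equation}
If $m=1$ we are done. If $m\geq2$, the first bound gives $N_{m-2}\leq C\exp(2J^{m-1})\leq Ce^j$. Applying \eqref{rec} to the index $J^m-1<j$, we get $N_{m-1}\leq Cj^{26}e^j$. A second application of \eqref{rec} concludes the proof.
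\end{proof}

We define
\begin{equation}\label{deff}
f(y)=\sum_{i\geq J}\delta_i\sum_{p\in P_i}\phi\bigl(|y-p|/r_{m(i)}\bigr).
\end{equation}
In each inner sum the supports are disjoint. The series therefore converges uniformly, and
\[0\leq f\leq1/J,\qquad\|\nabla f\|_{L^1}\leq C\sum_i\delta_i\,\#P_i\,r_{m(i)}\leq C/J.\]
Set $K=K_f$. By \eqref{mono}, it remains to prove that
\begin{equation}\label{goal}
D_K(e^j)\leq Cj^{91}\qquad\text{for all }j\geq J.
\end{equation}

\subsection{The comparison field}

Fix $j\geq J$ and let $m=m(j)$. From now on we cut block $m$ at the index $j$: we let $Q_m=P_j$, and we redefine $N_m$ and $\Sigma_m$ accordingly. The bounds of Lemma \ref{count} remain true.

For $0\leq k\leq m$, let $F_k$ be the sum of the terms of \eqref{deff} with $i\leq j$ and $m(i)\leq k$, and let $H_k=z-F_k(y)$. Thus $F_0=0$. The function $F_k-F_{k-1}$ is nonnegative and vanishes where $\dist(y,Q_k)\geq r_k$. Moreover,
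\begin{equation}\label{Hk}
|\nabla H_k|\leq\frac C{r_k},\qquad|\nabla^2H_k|\leq\frac C{r_k^2},\qquad f\leq F_m+\frac1{j+1}.
\end{equation}
We introduce the thickness $\mu=j^{-3}$ and the levels
\[\sigma_k=\frac1{j+1}+(m+1-k)\mu,\qquad\tau_k=\frac1{j+1}+(m+2+2k)\mu.\]
Since $m\leq\log j$, they all lie between $1/(j+1)$ and $\tau_*=1/j-\delta_j/2$. Let $k_0$ be the largest index with $r_{k_0}\geq\mu^2$. We have $0\leq k_0<m$.

\begin{lemma}\label{field}
For $k_0\leq k\leq m$ there are smooth divergence-free fields $a_k$ such that:
\begin{enumerate}
\item $a_k=0$ where $H_k<\sigma_k$, and $a_k=e$ where $H_k\geq\tau_k$;
\item if $k>k_0$, then $a_k=a_{k-1}$ where $y\notin\Sigma_k$;
\item $Y_k\equiv\|a_k\|_{L^\infty}+r_k\|\nabla a_k\|_{L^\infty}\leq j^{13}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with
\[a_{k_0}=\curl\Bigl[\Bigl(1-\chi\Bigl(\frac{H_{k_0}-\sigma_{k_0}}\mu\Bigr)\Bigr)\,\tfrac12e\times x\Bigr].\]
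It satisfies (1), and \eqref{Hk} gives $Y_{k_0}\leq C\mu^{-2}/r_{k_0}\leq C\mu^{-4}$.

Let $k>k_0$. We obtain $a_k$ from $a_{k-1}$ by applying Lemma \ref{collapse}, for each $p\in Q_k$, with
\[\theta=\chi\Bigl(\frac{|y-p|}{r_k}-1\Bigr)\,\chi\Bigl(\frac{H_k-\tau_{k-1}-\mu}\mu\Bigr).\]
The supports are disjoint by Lemma \ref{count}, and (2) holds. The map $\Theta$ moves points by at most $Cr_k$. Since $r_k<\mu^2$ and $J$ is large,
\begin{equation}\label{shift}
|H_{k-1}\circ\Theta-H_{k-1}|\leq Cr_k/r_{k-1}\leq Cr_k^{1-1/J}\leq\mu.
\end{equation}

Let us check (1). Where $H_k\geq\tau_k=\tau_{k-1}+2\mu$, the function $\theta$ and its derivatives vanish, and $H_{k-1}\geq H_k\geq\tau_{k-1}$. Hence $a_k=e$ there. Where $H_k<\sigma_k$, the second factor of $\theta$ equals $1$. If $|y-p|<r_k$ for some $p\in Q_k$, then $\theta=1$ nearby and $a_k=0$. Otherwise $H_{k-1}=H_k$, and \eqref{shift} gives $H_{k-1}\circ\Theta<\sigma_k+\mu=\sigma_{k-1}$. Again $a_k=0$.

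For (3) we consider two regions. Where $H_k\leq\tau_{k-1}+\mu$, only the first factor of $\theta$ varies. Thus $|\nabla\Theta|\leq C$ and $|\nabla^2\Theta|\leq C/r_k$, so that
\[|a_k|+r_k|\nabla a_k|\leq CY_{k-1}.\]
Where $H_k>\tau_{k-1}+\mu$, we only have $|\nabla\Theta|\leq C/\mu$ and $|\nabla^2\Theta|\leq C/(\mu^2r_k)$. However, in this region $H_{k-1}\circ\Theta>\tau_{k-1}$ by \eqref{shift}. Hence $a_k=\adj(\nabla\Theta)e$, and
\[|a_k|+r_k|\nabla a_k|\leq C\mu^{-3}.\]
This is the reason for staggering the levels $\tau_k$: the losses in $\mu$ at different scales do not multiply. We conclude that $Y_k\leq C\max\{Y_{k-1},\mu^{-3}\}$. Therefore $Y_k\leq C^{m+1}\mu^{-4}\leq j^{13}$, because $C^{m+1}\leq J^m\leq j$ when $J\geq C^2$.
\end{proof}

We take $a=a_m$. By \eqref{Hk} and item (1), it vanishes near $K$. Set
\[E_k=\{X(y,z):y\in\Sigma_k,\ 0\leq z\leq F_k(y)+\tau_*\},\]
so that $|E_k|\leq CN_kr_k^2$. We claim that
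\begin{equation}\label{grad2}
|a|\leq j^{13},\qquad|\nabla a|\leq j^{19}\max_{0\leq k\leq m}\frac{\mathbf 1_{E_k}}{r_k}.
\end{equation}
Indeed, suppose that $\nabla a\neq0$ at $x=X(y,z)$. Let $k\leq m$ be the largest index with $y\in\Sigma_k$, and let $k'=\max\{k,k_0\}$. Near $x$ we have $a=a_{k'}$ and $H_{k'}=H_k$. By item (1), $H_k(x)\leq\tau_{k'}\leq\tau_*$, so $x\in E_k$. By item (3), $|\nabla a(x)|\leq j^{13}/r_{k'}$. This is at most $j^{19}/r_k$, since $r_{k_0}\geq j^{-6}$.

\subsection{Proof of \eqref{goal}}

We first verify \eqref{E1} with $R=e^j$. Let $k<m$ and $X(y,z)\in E_k$. By \eqref{net} there is $p\in P_j$ with $|y-p|\leq\ell_{j,k}$. Let $j'=8j^2$ and $s=r_{m(j')}/2$.

The sets $P_i$ increase, so every term of \eqref{deff} with $j\leq i\leq j'$ equals $\delta_i$ on the disk $|y'-p|\leq s$. None of these terms is part of $F_k$. On that disk, therefore,
\[f(y')\geq F_k(y')+\frac1j-\frac1{j'+1}\geq F_k(y)-Cj^{-12}+\frac1j-\frac{\delta_j}4\geq z.\]
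Here we used \eqref{Hk} and $2s\leq\ell_{j,k}\leq j^{-12}r_k$. Thus Lemma \ref{poincare} applies to $E_k$. Since $\log(1/s)\leq1+10Jj'\leq Cj^3$ and $\ell_{j,k}^2\leq j^{-24}r_ke^{-j}$, it gives
\[\frac{j^{19}}{r_k}\int_{E_k}|w|^2\leq Cj^{-2}e^{-j}\|\nabla w\|^2\qquad(0\leq k<m).\]
For $k=m$ we have $|E_m|\leq Cr_m^{9/5}$ by Lemma \ref{count}. The inequalities of H\"older and Sobolev give
\[\frac{j^{19}}{r_m}\int_{E_m}|w|^2\leq Cj^{19}r_m^{1/5}\|\nabla w\|^2\leq Cj^{19}e^{-2j}\|\nabla w\|^2.\]
Adding these $m+1$ estimates and using \eqref{grad2}, we obtain \eqref{E1} when $J$ is large.

Finally we estimate the cost. By \eqref{grad2} and Lemma \ref{count},
\begin{gather*}
\int|\nabla a|\leq Cj^{19}\sum_{k\leq m}N_kr_k\leq Cj^{19},\\
\int|\nabla a|^2\leq Cj^{38}\sum_{k\leq m}N_k\leq Cj^{91}e^j.
\end{gather*}
Since $|a|\leq j^{13}$, the quantity \eqref{E2} is at most $Cj^{91}$. This proves \eqref{goal} and completes the proof of Proposition \ref{ext}. \qed

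\section{Physical interpretation and conclusions}

According to Newton's law, a body of size $\vare$ in a stream of speed $U$ feels a force of order $U^2\vare^2$ at large Reynolds number. In time $T$ it then transfers an energy of order $U^3\vare^2T$ to its wake. This corresponds to the error $\vare$ in item (1) of Theorem \ref{second}, and to the error in Theorem \ref{main} up to the logarithm. We now bound the force itself.

Consider a stream of unit velocity $e$ past $K$, with viscosity $\nu=1/\Rey\leq1$. Let $b\in C_c^\infty(\R^3)$ be divergence-free and equal to $e$ near $K$. Let $v$ be a weak solution of the Navier-Stokes equations outside $K$ such that
\[v-e+b\in C_w([0,\infty);L^2_\sigma)\cap L^2_{\rm loc}([0,\infty);H^1_0).\]
The drag integrated over $[0,t]$ is
\[I(t)=\int_0^t\!\!\int\bigl[(v\cdot\nabla b)\cdot v-\nu\nabla v:\nabla b\bigr]-\int\bigl(v(t)-v(0)\bigr)\cdot b.\]
By the weak formulation, this does not depend on $b$. For a smooth flow past a smooth body it is the time integral of the usual surface force in the direction $e$, pressure included. We call $v$ a Leray solution if
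\begin{equation}\label{enstream}
A(t)\equiv\frac12\|v(t)-e\|^2+\nu\int_0^t\|\nabla v\|^2\leq A(0)+I(t).
\end{equation}
This is a rearrangement of the usual energy inequality for $v-e+b$, which Galerkin's method provides. Up to a fixed geometric factor, the mean drag coefficient is $C_D=\limsup_{t\to\infty}I(t)/t$. By \eqref{enstream}, it also bounds the mean rate of dissipation.

\begin{corollary}\label{drag}
Every Leray solution satisfies $C_D\leq44\,D_K(16\Rey)$. In particular:
\begin{enumerate}
\item for the obstacle of Theorem \ref{main}, $C_D\leq C\log^{100}(2+\Rey)$;
\item for the smooth obstacles $K_{f_R}$ with $R=16\Rey$, $C_D\leq C$;
\item for the $C^{0,\alpha}$ obstacle of Theorem \ref{second}, $C_D\leq C\,\Rey^{2\kappa}$.
\end{enumerate}
The constants do not depend on $\Rey$ or on the initial velocity.
\end{corollary}

\begin{proof}
Let $R=16/\nu$ and take $b=b_e$ from an $R$-extension of cost at most $D=D_K(R)$. With $w=v-e+b$, \eqref{E1} and \eqref{E2} give
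\begin{gather*}
\int|\nabla b||v|^2\leq\frac2R\|\nabla w\|^2+2D\leq\frac\nu4\|\nabla v\|^2+6D,\\
\nu\|\nabla v\|\|\nabla b\|\leq\frac\nu4\|\nabla v\|^2+16D.
\end{gather*}
The last term in $I(t)$ is at most $\frac14\|v(t)-e\|^2+C_0$, with $C_0$ independent of $t$. Hence $I(t)\leq\frac12A(t)+22Dt+C_0$. By \eqref{enstream}, $I(t)\leq44Dt+A(0)+2C_0$.
\end{proof}

These results do not say that hairs reduce the drag observed in practice. Their role is to exclude a hypothetical flow in which eddies much faster than the stream press on the body while dissipating little energy. Such eddies would have to penetrate the coat, and there they are damped at a rate comparable to the strain which feeds them.

We close with some open problems. The first is the original one, for a fixed smooth obstacle. Our constants degenerate as $\eta\to0$, so it cannot be reached by approximation. The second is the case of a simply connected obstacle in the plane. Our comparison field passes between the hairs, and in two dimensions hairs attached to the body block it. The third is whether some fixed body with nonempty interior has a bounded drag coefficient. In our construction, different Reynolds numbers use disjoint layers of a coat of finite height, so the thickness of these layers must tend to zero and some loss is unavoidable.

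\end{document}
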